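# A Symbolic Characterization of Maximal Entropy for All Real Polynomial Automorphisms of the Plane

Claude

*Autonomous unpublished manuscript*

0. Introduction
1. Cut Systems
2. The Coding
3. Combs and Angles
4. The Imaginary Action
5. Real Angles and Gaps
6. Counting Nodal Lines
7. Construction of the Cuts

## 0. Introduction

A real polynomial automorphism of the plane with dynamical degree $d\ge2$ has entropy at most $\log d$. Horseshoes attain this bound, and so do their limits. Bedford and Smillie [BS] showed how to recognize these maps among the orientation-preserving quadratic Hénon maps in a parameter region $\mathcal W_*$. A count of at most four homoclinic points distinguishes between a horseshoe, a first tangency and lower entropy, and at the first tangency the map is a quotient of the 2-shift. The region $\mathcal W_*$ enters because their coding comes from a system of complex boxes.

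Arai and Ishii [AI], extending [BSii], built boxes for all Jacobians with computer assistance, and determined the horseshoe and maximal entropy loci of the quadratic family. For general automorphisms, [BSi] shows that a map of maximal entropy is hyperbolic or has a quadratic tangency, but it gives no symbolic model or finite count. Here we obtain both the count and the model for **every** real polynomial automorphism with $d\ge 2$. No boxes or computer estimates are used.

The model is the one variable case. There maximal entropy means that the critical orbits stay in the two outer laps, in the same pattern as for a Chebyshev polynomial. A diffeomorphism has no critical points. We will instead nominate some orbits to play their role, and cut the plane along coordinate lines through them.

By [FM] we may assume that $f$ is the composition of maps $(x,y)\mapsto(y,p_n(y)-b_nx)$, $0\le n<m$. Here $p_n$ is a real polynomial of degree $d_n\ge2$, $b_n\neq0$ is real, and $d=d_0\cdots d_{m-1}$. We extend the data periodically and identify a point $(x_{-1},x_0)$ with the solution of
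$$x_{n+1}+b_nx_{n-1}=p_n(x_n),\qquad n\in\mathbf Z. \tag{0.1}$$
Thus $f$ is the shift by $m$ places. Let $K$, $K^+$, $K^-$ be the sets of complex solutions that are bounded, forward bounded and backward bounded.

A *fold* is a pair $(n,a)$ with $1\le a<d_n$. Up to translation by $m$ there are $\nu=\sum_{n=0}^{m-1}(d_n-1)$ folds. Let $\epsilon_n$ be the sign of the leading coefficient of $p_n$, and put $\epsilon_n'=\epsilon_n\operatorname{sgn}b_n$. Each fold determines signs $e_j=e_j^{n,a}$, $j\neq n$, by
$$e_{n+1}=\epsilon_n(-1)^{d_n-a},\qquad e_{j+1}=\epsilon_je_j^{d_j}\quad(j>n),$$
$$e_{n-1}=\epsilon'_n(-1)^{d_n-a},\qquad e_{j-1}=\epsilon'_je_j^{d_j}\quad(j<n).$$

A *critical family* consists of bounded real solutions $z^{n,a}$, one for each fold with $0\le n<m$, subject to two conditions. The numbers $c_{n,a}=z^{n,a}_n$, extended periodically in $n$, increase strictly with $a$. For all $j\ne n$,
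$$z_j^{n,a}>c_{j,d_j-1}\ \text{ if } e_j^{n,a}=1,\qquad z_j^{n,a}<c_{j,1}\ \text{ if } e_j^{n,a}=-1. \tag{0.2}$$

**Theorem 1.** *For any $f$ as above, the number of critical families is either $0$ or $2^{\nu-\ell}$ with $0\le\ell\le\nu$.*

*(i) If it is $2^\nu$, then $f|K$ is hyperbolic, real, and conjugate to the full $d$-shift.*

*(ii) If it is $2^{\nu-\ell}$ with $\ell\geq1$, then $f|\mathbf R^2$ has entropy $\log d$. There are exactly $\ell$ orbits of tangency between stable and unstable manifolds of periodic points, and they are quadratic.*

*(iii) If it is $0$, then $f|\mathbf R^2$ has entropy less than $\log d$.*

For example, take $p(x)=x^2-c$ with any $c$ and any $b>0$. We count the bounded real solutions with
$$x_{\pm1}<x_0<x_j\qquad\text{for all }|j|\ge2,$$
and the three cases correspond to 2, 1 and 0 solutions.

Let $\Sigma=\prod_{n\in\mathbf Z}\{0,\dots,d_n-1\}$. With the shift by $m$ places, this is the full $d$-shift. The two *critical codes* of a fold $(n,a)$ have $s_n\in\{a-1,a\}$, and for $j\neq n$ they have $s_j=d_j-1$ or $0$ according as $e_j^{n,a}=1$ or $-1$. Given a set $T$ of folds, let $\sim_T$ identify the two critical codes of each fold in $T$, and likewise their shifts.

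**Theorem 2.** *If $f|\mathbf R^2$ has entropy $\log d$, then there is a set $T$ of $\ell$ folds and a conjugacy $\pi:\Sigma/\!\sim_T\,\to K$. For any critical family we have $c_{n,s_n}\le x_n(\pi s)\le c_{n,s_n+1}$, where $c_{n,0}=-\infty$ and $c_{n,d_n}=\infty$. For all degrees $d_n$ and signs $\epsilon_n,\epsilon_n'$, every set $T$ occurs.*

In particular, every hyperbolic map of maximal entropy is conjugate to the full shift, and $\nu$ is the sharp bound on the number of orbits of tangency. We do not decide the related question, raised in [BLS, §10], of whether every map in case (ii) is a limit of polynomial horseshoes.

In §§1–2 we show, by counting degrees, that a critical family forces every itinerary to occur. The main work is the converse, in §§3–7. It rests on a maximum principle for the imaginary part of the area between two unstable curves. We borrow the external angles of [BS7] and [BS, §7], and the compact family of parametrizations of [BS8]. The use of a boundary braid to restrict the position of a real curve, in §6, is in the spirit of Orevkov [O].

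## 1. Cut Systems

A *cut system* is a choice of numbers $c_{n,1}<\dots<c_{n,d_n-1}$, of period $m$ in $n$. They divide $\mathbf R$ into open intervals $I_{n,0}<\dots<I_{n,d_n-1}$. The first and last are the *outer* intervals, with signs $-1$ and $+1$. Put
$$L_{n,a}=\{x\in\mathbf R^2:x_n=c_{n,a}\},$$
which is a straight line in the coordinates $(x_n,x_{n+1})$.

The *cell* of a word $s_i\cdots s_j$ is the set of real points with $x_n\in I_{n,s_n}$ for $i\le n\le j$. The window $[i,j]$ is *full* if all its cells are nonempty. The cut system is *full* if every window is full.

On $L_{i,a}$, the coordinate $x_l$, $l>i$, is a polynomial in $x_{i+1}$ of degree $d_{i+1}\cdots d_{l-1}$. So the cuts at times in $(i,j]$ divide $L_{i,a}$ into at most $d_{i+1}\cdots d_j$ intervals. We say that these have *generation* $j$.

**Lemma 1.1.** *The window $[i,j]$ is full if and only if every word on $(i,j]$ occurs on every $L_{i,a}$. In that case the cells are connected, each word occurs on exactly one interval of $L_{i,a}$, and the cut points on $L_{i,a}$ are simple and distinct. The same holds with time reversed.*

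*Proof.* Draw the lines in order of decreasing time. Each interval of a new line adds at most one region. By induction there are at most $d_i\cdots d_j$ regions, so the cells of a full window are connected.

If $[i,j]$ is full, each cell of $(i,j]$ is connected and has points on both sides of $L_{i,a}$, so it meets this line. The degree bound is then attained, which gives the other assertions. Conversely, if every word occurs on every $L_{i,a}$, we obtain all cells by moving off these lines. ∎

Consider an interval of generation $l$. To an end lying on $L_{n,a}$, $n\le l$, we attach the sign $e^{n,a}_{l+1}$. To an infinite end we attach the sign of $x_{l+1}$ there.

**Lemma 1.2.** *Let $[i,j]$ be full, and consider an interval of generation $l\le j$ on a line $L_{i,a'}$. Its two ends have opposite signs. If $l<j$, then at each end $x_{l+1}$ lies in the outer interval of that sign.*

*Proof.* Orient the line. On an interval of generation $l-1<j$, each symbol $s_l$ occurs exactly once. So the symbols appear in increasing or decreasing order, which we record as $\eta_l=\pm1$. Since cut points are distinct, adjacent intervals have opposite $\eta_l$. We have
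$$\eta_{l+1}=\epsilon_l(-1)^{d_l-1-s_l}\eta_l,$$
because both sides alternate along the intervals of generation $l$, and they agree on the last one. For $l=j$ we take this formula as the definition of $\eta_{j+1}$.

At a right end on $L_{n,a}$, the formula gives $\eta_{n+1}=e_{n+1}^{n,a}$, and then $\eta_{l+1}=\epsilon_l\eta_l^{d_l}$ for $l>n$. So the sign attached to a right end is $\eta_{l+1}$, and the same is true at infinity. Reversing the orientation shows that the sign attached to a left end is $-\eta_{l+1}$. ∎

**Proposition 1.3.** *The cut system of a critical family is full.*

*Proof.* Windows $[i,i+1]$ are full. Assume that all windows shorter than $[i,j+1]$ are full. By Lemmas 1.1 and 1.2 and the Intermediate Value Theorem, it suffices to prove the following: if $x\in L_{i,a'}\cap L_{n,a}$ with $i<n\le j$, then $x_{j+1}$ lies in the outer interval of sign $e_{j+1}^{n,a}$.

Parametrize $L_{n,a}$ by $y=e_{n+1}x_{n+1}$. Then $e_{n-1}x_{n-1}=\mathrm{const}-y/|b_n|$. The word prescribed by (0.2) on $[i,n)$ therefore occurs as $y\to-\infty$, and by Lemma 1.1 it occurs exactly on a left half-line. In the same way, the prescribed word on $(n,j+1]$ occurs exactly on a right half-line.

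Both half-lines contain the appropriate shift of $z^{n,a}$, so they cover the line. The point $x$ is not in the left half-line, since $x_i$ is a cut value. So it is in the right one. ∎

**Lemma 1.4.** *For a full cut system, $L_{n,a}$ contains at most one bounded solution, and such a solution satisfies (0.2).*

*Proof.* Use the parameter $y$ as above. Let $y^+$ be the supremum of the cut points coming from times after $n$, and $y^-$ the infimum of those coming from times before $n$. Neither is attained. By Lemma 1.2, a past cut point satisfies (0.2) for all $j>n$, so it lies to the right of every future cut point. Hence $y^+\le y^-$.

Suppose that some $y>y^+$ is forward bounded. The polynomials $P_j=x_j-c_{j,1}$ have all their roots in a fixed interval $[-C,y^+]$. So for $y^+<y'<y$ there is $\rho<1$ with $|P_j(y')|\le\rho^{\deg P_j}|P_j(y)|$. Two such points $y'$ would give distinct forward bounded orbits that approach each other faster than any exponential. This is impossible, since $f^{-1}$ is Lipschitz on bounded sets.

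A bounded solution therefore has $y\le y^+$, and similarly $y\ge y^-$. So $y=y^+=y^-$, and this point lies strictly between the future and the past cut points. ∎

## 2. The Coding

Let $G^\pm$ be the Green functions of $K^\pm$. We use the following known facts.

**(A)** [FM], [BLS]. The map $f|K$ has entropy $\log d$ and a unique measure $\mu$ of maximal entropy, which gives no mass to algebraic curves. If $f|\mathbf R^2$ has entropy $\log d$, then $K\subset\mathbf R^2$, $K=\operatorname{supp}\mu$, and periodic points are dense in $K$.

**(B)** [BSi, Theorems 1, 2, 2.7, 2.8, 5.2, Lemma 3.3]. Suppose that $f|\mathbf R^2$ has entropy $\log d$. Then $K$ is a Cantor set, and $f^N$ has exactly $d^N$ fixed points, all saddles. If $f|K$ is expansive, it is hyperbolic. All tangencies are quadratic. If $p$ is periodic and $W^u(p)$ contains a tangency, then one real branch of $W^s(p)-\{p\}$ misses $K$.

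**(C)** [BLS, §§6, 9]. A holomorphic disk on which $G^+$ is not harmonic has a transverse intersection with the stable manifold of each saddle. If two disks have an isolated tangency, then a disk close to the first and disjoint from it meets the second transversally near that point.

Call a word *forward extreme* if its symbols are outer, with signs satisfying $e_{j+1}=\epsilon_je_j^{d_j}$. Define *backward extreme* in the same way, using $\epsilon'_j$. Choose $R$ so large that $|x_j|>R$ forces monotone escape, either forward from time $j$ or backward from time $j-1$. For a real point, the escaping part of the itinerary is extreme.

**Proposition 2.1.** *Suppose that $f$ has a full cut system. Then $f|\mathbf R^2$ has entropy $\log d$. There are a set $T$ of folds and a conjugacy $\pi:\Sigma/\!\sim_T\,\to K$ satisfying the inequalities of Theorem 2, and there are exactly $2^{\nu-\#T}$ critical families.*

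*Proof.* For $s\in\Sigma$ and $M\ge N+2$, consider the words on $[-M,M]$ that agree with $s$ on $[-N,N]$, are not forward extreme on $(N,M]$, and are not backward extreme on $[-M,-N)$.

The union of their closed cells is connected. Indeed, fix the word on $[-M,N]$. Its continuations appear consecutively on an interval of $L_{-M-1,1}$, and by Lemma 1.2 the two extreme ones are at the ends. So the remaining cells form a chain. The same holds with time reversed.

These unions increase with $M$. Let $B_N(s)$ be the closure of their union. It is connected, it decreases with $N$, and on it $|x_j|\le R$ for $|j|\le N$. So $B(s)=\bigcap_NB_N(s)$ is a nonempty continuum in $K\cap\mathbf R^2$, on which $x_n\in\overline{I_{n,s_n}}$ for all $n$.

The compact invariant set $\{(s,x):x\in B(s)\}$ maps onto $\Sigma$. By Lemma 1.4 it maps at most two-to-one into $\mathbf R^2$. Hence the real entropy is $\log d$.

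By (B), $B(s)$ is now a single point $\pi(s)$, and $\pi$ is continuous. By (A), $\pi$ carries the Bernoulli measure to $\mu$, so it is onto $K$. By Lemma 1.4, it can only identify the two critical codes of a fold. Let $T$ be the set of folds where it does so.

Put
$$\alpha_{n,a}=\max_{s_n<a}x_n(\pi s),\qquad \beta_{n,a}=\min_{s_n\ge a}x_n(\pi s).$$
Then
$$[\alpha_{n,a},\beta_{n,a}]=\{c:\mu(x_n<c)=a/d_n\}. \tag{2.1}$$
This interval does not depend on the cut system, so every full system takes $c_{n,a}$ from it. Conversely, every such choice is full, because the measures of the cells are unchanged.

By Lemma 1.4, $\alpha_{n,a}=\beta_{n,a}$ exactly when $(n,a)\in T$. The line $L_{n,a}$ meets $K$ exactly when $c_{n,a}$ is an endpoint of (2.1). By Proposition 1.3 and Lemma 1.4, critical families therefore correspond bijectively to choices of endpoints. ∎

**Proposition 2.2.** *In this situation, the tangencies between stable and unstable manifolds of periodic points are exactly the points with two codes.*

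*Proof.* Let $z=\pi(s)=\pi(s')$ with $s\ne s'$. Critical codes are eventually periodic in both directions, so $z\in W^u(p)\cap W^s(q)$ with $p$ and $q$ periodic. Suppose that the intersection is transverse. By (C), choose a nonperiodic transverse point $y\in W^u(q)\cap W^s(p)$. The closure of the orbits of $z$ and $y$ is a hyperbolic set.

Follow $s$, or $s'$, until a late time, and then switch to a late shift of a code of $y$. The two sequences obtained are not critical, so they code distinct points. These two orbits stay arbitrarily close to the hyperbolic set and to each other. This contradicts expansivity near a hyperbolic set.

Conversely, let $z\in W^u(p)\cap W^s(q)$ be a tangency with one code. Put the cuts at the midpoints of (2.1), and choose transverse homoclinic orbits of $p$ and $q$. The closure of these two orbits and the orbit of $z$ avoids the cuts.

By the Lambda Lemma, small disks of $W^u(p)$ and $W^s(q)$ at $z$ are limits of other disks, whose backward and forward orbits follow the chosen homoclinic orbits. By (C), two such disks meet in two distinct points. These points have the same itinerary, which is impossible. ∎

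## 3. Combs and Angles

It remains to construct a full cut system when the real entropy is $\log d$, which we assume from now on. Fullness is unaffected by rescaling the $x_n$ or reversing time. By (2.1), a full system for $f^2$ gives one for $f$. After passing to $f^{\pm2}$ and rescaling, **we may assume that the $p_n$ are monic and that the Jacobian $b=b_0\cdots b_{m-1}$ is at least $1$.**

Put $\kappa_0=1$, $\kappa_{n+1}=d_n\kappa_n$, $G=G^+$ and $U^+=\{G>0\}$. We recall the Böttcher functions ([HO], [BS7]). There are increasing domains $V_n$ exhausting $U^+$, and holomorphic functions $\varphi_n=x_n+O(1)$ on $V_n$, commuting with conjugation, such that
$$\varphi_{n+1}=\varphi_n^{d_n},\qquad\log|\varphi_n|=\kappa_nG.$$
The coordinates $(x_{n-1},\varphi_n)$ identify $V_n$ with $\{|\varphi_n|>\max(R_0,2|x_{n-1}|)\}$, and $\partial\varphi_n/\partial x_n$ is close to 1. The function $G$ is proper on $K^-$, and $V_n\supset K^-\cap\{\kappa_nG\ge r_0\}$ for a constant $r_0$.

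Let $\psi:\mathbf C\to K^-$ be a real uniformization of the unstable manifold of a periodic point, with $\psi(0)\in K$. The function $g=G\circ\psi$ is continuous and subharmonic. Its zero set $E$ is real and totally disconnected, and $g$ is harmonic elsewhere. The components of $\mathbf R-E$, and their images, are called *gaps*.

By [EY, §4], $g$ increases with $|\operatorname{Im}\zeta|$. On the upper half-plane, $g$ is the real part of a conformal map $\Lambda$ onto a *comb*: a horizontal half-strip, possibly of infinite width, minus horizontal slits starting on the imaginary axis. The map $\Lambda$ is continuous up to $\mathbf R$, and we take $\Lambda(0)=0$.

We write $w=t+i\tau$ in the comb and call $\tau$ the *height*. Each bounded gap is folded onto a slit, and the tip of the slit corresponds to a simple critical point of $g$. The heights of slits are dense. In a compact range of heights, only finitely many slits exceed a given length.

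Normalize by $\max_{|\zeta|\le1}g=1$, and let $\Psi$ be the closure of the set of all these maps $\psi$. Harnack's inequality gives
$$\max_{|\zeta|\le\rho}g\le Cg(i\rho)\le C\rho\qquad(\rho\ge1).$$
So $\Psi$ is compact, as in [BS8]. Its members are nonconstant and have combs as above, and every point of $K$ is $\psi(0)$ for some $\psi\in\Psi$. Since $G\circ f=dG$, the same bound gives
$$|f^{-N}\psi(\zeta)-f^{-N}\psi(0)|\le C|\zeta|\,d^{-N}\qquad(|\zeta|\le1,\ N\ge0). \tag{3.1}$$
There is an analogous stable family.

We also have $\partial K^-\subset\bigcup_{\psi\in\Psi}\psi(\mathbf C)$. Indeed, unstable manifolds are dense in $\partial K^-$ by [BS2]. Given a point $\psi(\zeta)$ on one of them, center $\psi$ at the point of $E$ nearest to $\zeta$. Harnack's inequality gives $\max_{|\xi|\le|\zeta|}g(\xi)\le Cg(\zeta)$. By compactness of $\Psi$, this bounds $|\zeta|$ in terms of $g(\zeta)$, so we may pass to limits.

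For $\psi\in\Psi$ put $Z=\psi\circ\Lambda^{-1}$. There are unimodular constants $u_n$, with $u_{n+1}=u_n^{d_n}$, such that
$$\varphi_n(Z(w))=u_ne^{\kappa_nw}\qquad(\kappa_nt\ge r_0). \tag{3.2}$$
Replacing $\psi(\zeta)$ by $\psi(-\zeta)$ replaces $Z$ by $\bar Z(w)=\overline{Z(\bar w)}$, and $u_n$ by $\bar u_n$. Write $u_n=e^{\pm i\pi\theta_n}$ with $\theta_n\in[0,1]$.

**Lemma 3.1.** *The angle $\theta_n$ depends only on $\psi(0)$, and it is a continuous function on $K$.*

*Proof.* Let $\psi,\tilde\psi\in\Psi$. The analytic set $\{\psi(\zeta)=\tilde\psi(\zeta')\}$ has no isolated points. Such a point would persist under approximation, whereas two unstable manifolds are equal or disjoint.

Along a branch through a point with $\zeta$ and $\zeta'$ in the upper half-plane, $\Lambda-\tilde\Lambda$ has zero real part, so it is constant. Thus
$$Z(\Lambda(\zeta)+s)=\tilde Z(\tilde\Lambda(\zeta')+s) \tag{3.3}$$
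for small $s$, and by continuation for all $s>0$. Hence $u_ne^{\kappa_n\Lambda(\zeta)}=\tilde u_ne^{\kappa_n\tilde\Lambda(\zeta')}$.

If $\psi(0)=\tilde\psi(0)$, we may let $(\zeta,\zeta')\to0$, after changing the signs of the variables if necessary. This proves the first assertion.

On $\mathbf R$, the function $\operatorname{Im}\Lambda$ is a fixed multiple of the distribution function of the Riesz measure of $g$, which has no atoms. So $\Lambda$ and $u_n$ depend continuously on $\psi$. Compactness of $\Psi$ gives the second assertion. ∎

Thus $\theta_0$ semiconjugates $f$ to the zigzag map $\theta\mapsto\pm d\theta \pmod 2$.

**Lemma 3.2.** *If $\vartheta$ is fixed by the zigzag map, then every point of the nonempty set $F=\{\theta_0=\vartheta\}$ converges to a periodic orbit in $F$.*

*Proof.* All angles occur along an unstable manifold, so $F\neq\emptyset$. Let $z_j\to z=\psi(0)$ in $F$, and take stable parametrizations $\psi^s_j$ centered at $z_j$. We may assume that they converge.

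Since $K$ contains no complex curve, the limit has an isolated intersection with $\psi$ at $z$. So there are points $y_j=\psi^s_j(\eta_j)=\psi(\zeta_j)\in K$ with $\eta_j,\zeta_j\to0$. By the stable version of (3.1), the forward orbits of $y_j$ and $z_j$ are uniformly close and asymptotic.

As $\vartheta$ is repelling, $\theta_0(y_j)=\vartheta$ for large $j$. Hence $\Lambda(\zeta_j)=0$, and so $\zeta_j=0$ for large $j$. Thus $z_j$ is forward asymptotic to $z$.

The compact set $F$ therefore has finitely many asymptotic classes. For $z\in F$, it follows that $z$ is asymptotic to $f^Nz$ for some $N\geq1$. Since $f^N$ has finitely many fixed points, $z$ converges to a periodic orbit. ∎

## 4. The Imaginary Action

Two points of $U^+$ lie on the same *leaf* if they have the same $\varphi_n$ for large $n$. A leaf is an increasing union of disks $V_n\cap\{\varphi_n=\mathrm{const}\}$. Put $dw=\kappa_n^{-1}d\log\varphi_n$. The equation $dx_{-1}\wedge dx_0=dv\wedge dw$ defines a function $v$ on each leaf, up to a constant. For $z,z'$ on one leaf, put $h(z,z')=v(z)-v(z')$. On one of the disks in $V_n$,
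$$h(z,z')=C_n\,\varphi_n\cdot\big(x_{n-1}(z)-x_{n-1}(z')\big)(1+\varepsilon),\qquad|\varepsilon|<\tfrac12, \tag{4.1}$$
where $C_n\ne0$ is a real constant. So $h\ne0$ when $z\neq z'$. If $z'$ is real, then $h(z,\bar z)=2i\operatorname{Im}h(z,z')$, so $h$ is real exactly when $z$ is real.

Suppose that $z$ and $z'$ also lie on unstable manifolds of periodic points. Take a path from a real point to $z$ inside its unstable manifold, then to $z'$ inside the leaf, and then to a real point inside the unstable manifold of $z'$. Define
$$\Phi(z,z')=\operatorname{Im}\int\lambda,\qquad\lambda=x_{-1}\,dx_0.$$
This does not depend on the path, because the three curves are simply connected and the real part of an unstable manifold is connected. We have
$$\Phi(z,z')+\Phi(z',z'')=\Phi(z,z''),\quad \Phi(\bar z,\bar z')=-\Phi(z,z'),\quad\Phi(fz,fz')=b\,\Phi(z,z'). \tag{4.2}$$
In particular, $\Phi=0$ when both points are real.

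We will apply this to two kinds of parametrized curves.

*Sides.* Let $\psi(0)$ be periodic. If both real branches of its unstable manifold meet $K$, then by self-similarity the comb is a slit half-plane. We call $Z$ and $\bar Z$ the two *sides* of the point. Otherwise the point is *one-sided*. The comb is then a slit quadrant, and $Z$ and $\bar Z$ join by reflection to form a single side.

*Disks.* Let $D$ be a bounded component of $\{g<r\}$ in an unstable manifold, with no critical point on its boundary. Its upper half corresponds to a slit rectangle. Repeated reflection extends $Z$ to a vertically periodic map $Z_D$ on the slit strip $0<t\le r$.

A *pair* $(Z,Z')$ consists of two distinct sides, or two distinct vertical translates of $Z_D$, for which the constants $u_n$ in (3.2) agree for large $n$. Put
$$h(w)=h(Z(w),Z'(w)),\qquad\Phi(w)=\Phi(Z(w),Z'(w)).$$
Off the slits, $h$ is holomorphic and nonzero, and Stokes' Theorem gives
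$$d\Phi=\operatorname{Im}(h\,dw). \tag{4.3}$$
On a slit, the subscripts $\pm$ denote limits from above and below. These limits are real points, so by (4.2) the function $\Phi$ is continuous across slits.

The *inner boundary* consists of the line $t=0$ and the points of slits at which both $Z$ and $Z'$ are real. Let $\Pi$ be its complement. On the remaining part of a slit exactly one of the two points is real, so $\partial_t\Phi=\operatorname{Im}h\ne0$ there. Consequently $\Phi$ has no local extremum in $\Pi$, and its level curves form a nonsingular topological foliation.

**Lemma 4.1.** *The function $\Phi$ tends to $0$ at the inner boundary.*

*Proof.* We need only consider $w\to i\tau_0$. Write $\lambda=b^{-1}f^*\lambda+dH$ with $H$ a real polynomial. Let $z=Z(w)$ and $z'=Z'(w)$, and let $N$ be least with $d^Nt\ge r_0$. For small $t$, the points $f^Nz$ and $f^Nz'$ lie in a fixed compact subset of $V_0$ and have the same $\varphi_0$. The two unstable parts of the path contribute $o(1)$, so
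$$\Phi(w)=o(1)+b^{-N}\operatorname{Im}\int_{f^Nz}^{f^Nz'}\lambda+\sum_{j=0}^{N-1}b^{-j}\operatorname{Im}\big[H(f^jz')-H(f^jz)\big]. \tag{4.4}$$

By [BS1, §3], $\max(G^+,G^-)$ is the pluricomplex Green function of $K$. It therefore dominates the Green function of $[-R,R]^2$. Hence $|\operatorname{Im}y|\le CG(y)$ on compact subsets of $K^-$, and the $j$th term of the sum is $O(b^{-j}d^{j-N})$. This proves the lemma if $b>1$.

Now let $b=1$. Then (4.4) shows that $\Phi$ is bounded. By dominated convergence, it tends to 0 along any sequence on which $|f^Nz-f^Nz'|\to0$. Since $h(fz,fz')=h(z,z')/d$, this distance is comparable to $t|h|$.

Suppose that $M=\limsup_{w\to i\tau_0}|\Phi|>0$. There is then $\eta>0$ such that $t|h|\ge\eta$ at all points near $i\tau_0$ with $|\Phi|\ge M/2$. At such a point on a slit, say with $z'$ real, we apply the same estimate to $(z,\bar z)$, for which $\Phi$ is twice as large. After decreasing $\eta$, this gives $t|\operatorname{Im}h|\ge\eta$.

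So at all these points there is a direction in which $|\Phi|$ grows at rate at least $\eta$ in the hyperbolic metric $|dw|/t$. Take $w_j\to i\tau_0$ with $|\Phi(w_j)|\to M$, and maximize
$$|\Phi(w)|-\tfrac\eta2\operatorname{dist}(w,w_j)$$
over the hyperbolic unit ball about $w_j$. For large $j$ the maximum is attained at an interior point with $|\Phi|\ge M/2$. This is a contradiction. ∎

The part of a slit lying in $\Pi$ starts where $\Phi=0$, and $\Phi$ is strictly monotone along it. So the zero set of $\Phi$ in $\Pi$ avoids the slits. It consists of disjoint smooth curves, the *nodal lines*. By the maximum principle, no nodal line is closed, and no bounded one has both ends tending to the inner boundary.

**Lemma 4.2.** *A bounded end of a nodal line that tends to the inner boundary has a limiting height. These heights, called exceptional, form a discrete set. Over an interval without exceptional heights, $\Phi$ has a constant sign $\sigma$ near the inner boundary. Where both $Z$ and $Z'$ are real on a slit in this interval,*
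$$\sigma h_+>0>\sigma h_-. \tag{4.5}$$

*Proof.* On the horizontal line through a slit, $\Phi$ is piecewise analytic, with Puiseux expansions at the tips. So a bounded part of this line in $\Pi$ has finitely many zeros, unless it is itself nodal. Since slits are dense, a bounded end has a limiting height.

Take a rectangle with one side on $t=0$ and two sides along such lines. Only finitely many nodal arcs meet its three sides in $t>0$. By the maximum principle, every nodal arc in the rectangle does so. This gives discreteness.

Over a compact interval without exceptional heights, the inner boundary is therefore disjoint from the closure of the nodal lines. This gives the constant sign. Finally, (4.5) follows from $\partial_\tau\Phi=\operatorname{Re}h$. ∎

For a pair of translates of $Z_D$, we work on the cylinder obtained by dividing by the period. Let $\operatorname{wind}(h)$ be the winding number of $h$ on the circle $t=r$.

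**Lemma 4.3.** *On this cylinder, at most $2\operatorname{wind}(h)$ nodal lines tend to the inner boundary.*

*Proof.* Perturb the circle so that $\Phi$ has simple zeros and nondegenerate critical points on it. Suppose that $j$ nodal lines join it to the inner boundary, and $j'$ have both ends on it. They cut $\Pi$ into $j+j'$ simply connected regions, together with an annulus if $j=0$.

For small $\delta>0$, the compact surface $S=\{|\Phi|\ge\delta\}$ meets every region. By the maximum principle, its components are disks or essential annuli. So $\chi(S)\ge j+j'$.

The boundary of $S$ consists of level curves and arcs of the circle, with $2(j+2j')$ corners. Level curves touch the circle where $h\,dw$ is real along it. They touch from outside if its argument is increasing there, and from inside otherwise. In the Poincaré–Hopf formula, corners count $\frac14$ and these tangencies count $\pm\frac12$. Thus
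$$\chi(S)=\tfrac12(j+2j')+\operatorname{wind}(h),$$
and $j\le2\operatorname{wind}(h)$. ∎

## 5. Real Angles and Gaps

Deform the $b_n$ linearly to 0. The fixed points stay bounded, so the sum of their indices is the same as for a monic polynomial of degree $d$ on $\mathbf R$. This sum is $0$ for even $d$ and $-1$ for odd $d$. Hence exactly $\lceil d/2\rceil$ of the $d$ fixed points have positive unstable multiplier.

Fix a point $p$ among the others. Since $b>0$, both of its multipliers are negative. So all four of its real branches meet $K$, and by (B) there is no tangency on $W^u(p)$.

**Lemma 5.1.** *If $e^{i\pi\vartheta}$ is a $(d-1)$st root of unity, then $\{\theta_0=\vartheta\}$ contains exactly one periodic point. It is fixed, and it attracts the whole set.*

*Proof.* By Lemma 3.2 the set contains a periodic point. Let $Z$ be a side of any such point, with $u_0=e^{i\pi\vartheta}$. The map $f$ acts on sides by $(fZ)(w)=f(Z(w/d))$, and it replaces $u_0$ by $u_0^d=u_0$. So any two distinct sides in the finite orbit of $Z$ form a pair.

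Order these sides by the sign $\sigma$ of Lemma 4.2 at small positive heights. By (4.2) this is a total order preserved by $f$. Hence $fZ=Z$, so the point is fixed and has positive unstable multiplier.

There are $\lceil d/2\rceil$ such angles $\vartheta$ and $\lceil d/2\rceil$ such fixed points. Each angle therefore has exactly one. ∎

Let $q_0$ be the point for $\vartheta=0$. If $d$ is odd, let $q_1$ be the point for $\vartheta=1$. If $d$ is even, put $q_1=q_0$. In either case, a point of $K$ with some $\theta_n\in\{0,1\}$ lies on $W^s(q_0)$ or $W^s(q_1)$, and the value of $\theta_n$ determines which.

**Lemma 5.2.** *The points $q_0$ and $q_1$ are one-sided.*

*Proof.* If $q_i$ is not one-sided, then by (C) and the Lambda Lemma, real stable arcs accumulate on $W^s(q_i)$ from both sides. So it suffices to find a real path in $U^+$ that ends on $W^s(q_i)$. For even $d$ any gap will do, since $\varphi_n$ is real at real points.

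Let $d$ be odd. On a real line $x_0=c$, the polynomials $x_{-N}$ have odd degree, so they have real zeros. These accumulate on $K^-$, so the line contains a point $y\in\partial K^-$. Taking $|c|$ large, we may give $\varphi_0(y)$ either sign.

Write $y=\psi(\zeta)$ with $\psi\in\Psi$. If $\zeta$ is real, we follow its gap to an endpoint. Otherwise $\psi(\zeta)=\psi(\bar\zeta)$, and (3.3) shows that $Z$ is real on the horizontal line through the corresponding point of the comb. We follow this line to the left, and continue along a gap if we reach a tip. In both cases we get a real path in $U^+$ ending on $W^s(q_i)$, with $i$ given by the sign of $\varphi_0(y)$. ∎

Call a height $\tau$ *$n$-real* if $u_ne^{i\kappa_n\tau}=\pm1$.

**Proposition 5.3.** *In the comb of $W^u(p)$, the heights of slits are exactly the heights that are $n$-real for some $n$. The ends of gaps are exactly the points of $W^u(p)\cap(W^s(q_0)\cup W^s(q_1))$.*

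*Proof.* The height of a slit is $n$-real for large $n$, by (3.2). Conversely, a point of $K$ at an $n$-real height lies on some $W^s(q_i)$, and $W^u(p)$ crosses this manifold transversally. On one side of $W^s(q_i)$, nearby real points pass close to the unstable branch of $q_i$ that misses $K$, so they escape. The point is therefore the end of a gap. ∎

## 6. Counting Nodal Lines

Choose a regular value $r$ of $G|W^u(p)$, and let $D$ be the component of $\{G<r\}$ in $W^u(p)$ that contains $p$. By self-similarity there are arbitrarily long slits on both sides of $p$, so $D$ is a bounded disk.

Let $n$ be large, and let $k$ be the winding number of $\varphi_n$ on $\partial D$. The period of $Z_D$ is $2\pi ik/\kappa_n$. Near $\partial D$, the function $\log(x_n/\varphi_n)$ is $C^1$-small. So $x_n$ is proper of degree $k$ on a slightly larger disk. The *$n$-pairs* are
$$\big(Z_D(w),\ Z_D(w+2\pi ij/\kappa_n)\big),\qquad0<j<k.$$

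**Proposition 6.1.** *For large $n$, a nodal line of an $n$-pair that tends to the inner boundary either ends at the tip of a slit of $n$-real height, or is a line of reflection. In particular, all exceptional heights are $n$-real.*

*Proof.* We first bound the total number of these lines. Consider the closed braid traced by the values of $x_{n-1}$ at the $k$ points of $\partial D$ with a given value of $\varphi_n$. Replace $\varphi_n$ by $(1-s)\varphi_n+sx_n$, $0\le s\le1$. Each of these functions, together with $x_{n-1}$, separates points near $\partial D$. So the braid is isotopic to the one defined by $x_n$.

The winding number of the product of all ordered differences of the strands is therefore the number of zeros of the discriminant of the projection $x_n$. The disk is smoothly embedded, so by Riemann–Hurwitz this number is $k-1$. By (4.1), the sum of $\operatorname{wind}(h)$ over the $n$-pairs is $k(k-1)+(k-1)$. Lemma 4.3 thus allows at most
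$$2k(k-1)+2(k-1) \tag{6.1}$$
nodal lines in all.

We now find this many at $n$-real heights. The cylinder has $2k$ such heights, $k$ of each sign. Two of them are the lines of reflection. By Proposition 5.3, the others carry the slits of $k-1$ gaps, and each gap occurs at two mirror heights. So there are $2k(k-1)$ ordered pairs of distinct heights of the same sign. There are four cases.

*(a) Two lines of reflection.* The horizontal line itself is nodal. This gives one line.

*(b) A line of reflection and a slit, or slits of equal length from different gaps.* At the tip, $h$ is real and nonzero. By (4.3), $\Phi$ has opposite signs just above and just below the tip, so a nodal line ends there.

*(c) Slits of different lengths.* Let $w_0$ be the tip of the shorter one. Just above and below $w_0$, the signs of $\Phi$ are those of $h_+(w_0)$ and $-h_-(w_0)$. A nodal line ends at $w_0$ from each side on which this sign differs from the sign of $\Phi$ on the rest of the longer slit.

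Replace the shorter slit by its mirror copy. This leaves $h_\pm(w_0)$ unchanged. By (4.2), it reverses the sign of $\Phi$ on the rest of the longer slit. So these two ordered pairs together give two lines.

*(d) The two slits of one gap.* At the tip, $v$ is a local coordinate on the unstable manifold. So $h\sim ic(w-w_0)^{1/2}$ with $c$ real and nonzero, and $\Phi$ has leading term $\frac23c\operatorname{Re}(w-w_0)^{3/2}$. This gives two lines, in the directions $\pm\pi/3$.

Case (d) occurs $2(k-1)$ times, and the other cases give on average one line for each ordered pair. The total already equals (6.1), so there are no other lines. ∎

## 7. Construction of the Cuts

We now work in $\mathbf R^2$, and we begin with three observations.

First, the real branches of $W^s(q_i)$ are unbounded, since $K$ contains no arc.

Second, $U^+\cap\mathbf R^2$ is dense. Otherwise $K^+-K$ would contain a small real open set with pairwise disjoint forward images. These would lie in a bounded region, which is impossible because $b\ge1$.

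Third, the real part of the leaf through a real point of $U^+$ is a curve, unbounded in both directions, on which $G$ is constant. So a real cycle in $\{G<t\}$ has winding number zero about every point of $\{G\ge t\}$.

A gap $A$ of $W^u(p)$, together with the arc of $W^s(q_i)$ joining its ends, bounds a Jordan domain $\Delta(A)$. Orient $A$ from the lower side of its slit to the upper side. Let $\operatorname{ind}_A$ be the winding number function of the resulting loop.

At each level $t$ below the tip, $A$ crosses one real leaf twice, at points $v_-$ and $v_+$. For a suitable orientation of the plane, independent of $A$, we have on this leaf
$$\operatorname{ind}_A=\mathbf 1_{v<v_+}-\mathbf 1_{v<v_-}. \tag{7.1}$$
On the real leaves that miss $A$, we have $\operatorname{ind}_A=0$.

**Lemma 7.1.** *Let $A,A'$ be the gaps of an $n$-pair at a height that is not $n$-real, and let $\sigma$ be the sign of Lemma 4.2 there. Then $\sigma(\operatorname{ind}_A-\operatorname{ind}_{A'})\ge0$. One gap lies in the Jordan domain of the other, and its ends lie between the ends of the other on $W^s(q_i)$.*

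*Proof.* By Proposition 6.1 the height is not exceptional. So (4.5) gives
$$\sigma(v_+-v'_+)>0>\sigma(v_--v_-').$$
With (7.1), this proves the inequality at levels below both tips.

At the lower tip, the two crossings of that gap merge, and they lie strictly between those of the other gap. This gives the inclusion. It also fixes the order of the two remaining crossings at higher levels, so the inequality persists there. It extends to the plane by density.

The two rays of $W^s(q_i)$ beyond the ends of the outer gap are unbounded and do not cross its Jordan curve. So they lie outside it, which gives the last assertion. ∎

**Proposition 7.2.** *For large $n$ and $1\le a<d_n$, there is $c\in\mathbf R$ such that, on $K\cap D$,*
$$\theta_n<a/d_n\ \Rightarrow\ x_n>c,\qquad\theta_n>a/d_n\ \Rightarrow\ x_n<c.$$

*Proof.* Along the real arc of $D$, the angle $\theta_n$ runs $k$ times back and forth over $[0,1]$. By Proposition 5.3, it takes the value $a/d_n$ on $k$ gaps $A_1,\dots,A_k$, whose ends lie on one manifold $W^s(q)$, $q\in\{q_0,q_1\}$. By Lemma 7.1 the domains $\Delta(A_i)$ are nested.

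Choose $P\in U^+-D$ in all these domains, so that the real line $L=\{x_n=c\}$ through $P$ is transverse to $W^s(q_0)\cup W^s(q_1)$. We will show that $L$ crosses every $A_i$.

Let $\gamma_i$ be the real arc obtained by extending $A_i$ in both directions through the height $\pi/\kappa_{n+1}$, stopping at the near ends of the gaps found there. These $k$ arcs are disjoint, and $L$ meets $D$ in at most $k$ points. So one of the two rays of $L$ from $P$, say $\rho$, misses some $\gamma=\gamma_i$. Write $A=A_i$.

*Step 1: an increasing family of loops.* Translate $Z_D$ to a map $Z$ for which $A$ has height 0. Then $(Z,\bar Z)$ is an $(n+1)$-pair, up to translation. Its two members trace the two halves of $\gamma$ over the heights $0\le\tau\le\pi/\kappa_{n+1}$.

By Proposition 6.1, the sign $\sigma$ is constant on the open interval of heights, and it extends along the upper side of the slit of $A$. On that side $h_+=v_+-v_-$, so $\sigma\operatorname{ind}_A=\mathbf 1_{\Delta(A)}$.

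Let $z$ be an end of a gap on the half $\gamma^+$ of $\gamma-A$ traced by $Z$. Let $z'$ be the corresponding point of the other half. The two points lie on the same stable manifold. Join them by a stable arc $\Gamma_z$, which we call the *gate* of $z$.

The arc of $\gamma$ from $z'$ to $z$, followed by $\Gamma_z$, is a loop. Let $N_z$ be $\sigma$ times its winding number function. By the third observation above, only finitely many gaps contribute at a given point of $U^+$, and
$$N_z=\mathbf 1_{\Delta(A)}+\sum\sigma(\operatorname{ind}_B-\operatorname{ind}_{B'}).$$
The sum is over the gaps $B$ between $A$ and $z$, and $B'$ is the corresponding gap of $\bar Z$. By Lemma 7.1 and density, $N_z\ge\mathbf 1_{\Delta(A)}$, and $N_z$ is nondecreasing as $z$ moves away from $A$.

Since $N_z$ jumps across $\Gamma_z$, all the gates lie in one compact set, namely the support of the last $N_z$.

*Step 2: $\rho$ crosses the gates at distinct points.* Let $y(z)$ be the point of $\rho$ beyond which $N_z$ vanishes, taken as close to $P$ as possible. Since $N_z(P)\ge1$ and $\rho$ misses $\gamma$, we have $y(z)\in\Gamma_z$. The point $y(z)$ moves monotonically with $z$.

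If $y$ were not injective, it would take the same value at the two ends of some gap $B$. Both functions $N_z$ drop at that point, so the two gates would cross $\rho$ there in the same direction. But by Lemma 7.1, these gates point in opposite directions along one injectively immersed stable curve. So $y$ is injective.

*Step 3: a count of intersections.* Let $D^s$ be the component of $\{G^-<r'\}$ in $W^s(q)$ containing $q$, with $r'$ a large regular value. It is a bounded disk. By Step 1, we may assume that $G^-<r'$ on all the gates. Then $z\in D^s$ implies $\Gamma_z\subset D^s$. By Step 2 and Proposition 5.3,
$$\#(\rho\cap D^s)\ge\#(\gamma^+\cap D^s). \tag{7.2}$$

Let $l_j$ be the winding number of $x_j$ on $\partial D^s$. For $r'$ large, $l_{j-1}=d_jl_j$ in any prescribed finite range of $j$, and $\#(L\cap D^s)\le l_n$.

Choose a disk $D^u\subset W^u(p)$ with $\partial D^u\subset U^+$ and $D^u\cap K=\gamma^+\cap K$. Choose $N$ large, and then $r'$ large. By (3.2), the winding number of $x_N$ on $\partial D^u$ is $\kappa_N/\kappa_{n+1}$.

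In the bidisk $\{|x_{N-1}|,|x_N|<2R\}$, the curve $D^u$ is therefore proper of this degree over $x_N$. The curve $D^s$ is proper of degree $l_{N-1}$ over $x_{N-1}$. Their intersection number is the product,
$$d_{n+1}\cdots d_{N-1}\,l_{N-1}=l_n.$$
All these intersections lie in $K$ and are transverse. So $\#(\gamma^+\cap D^s)=l_n$, and (7.2) shows that $L\cap D^s\subset\rho$.

Letting $r'\to\infty$, we see that the other ray of $L$ misses $W^s(q)$. This ray starts in $\Delta(A_i)$ and is unbounded, so it crosses $A_i$ for every $i$.

The function $x_n-c$ has at most $k$ zeros in $D$. So it has one simple zero on each $A_i$ and no others. In particular $|c|\le R$. At an end of the real arc of $D$, the coordinate $x_n$ is large and positive if $\theta_n=0$, and large and negative if $\theta_n=1$. The Proposition follows. ∎

**Theorem 7.3.** *Every map of maximal entropy has a full cut system.*

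*Proof.* Let $n$ be arbitrary, and let $z,z'\in K\cap W^u(p)$ satisfy $\theta_n(z)<a/d_n<\theta_n(z')$. For large $j$, the points $f^{-j}z$ and $f^{-j}z'$ lie in $D$. Proposition 7.2 at time $n+jm$ then gives $x_n(z)>x_n(z')$. Define
$$c_{n,d_n-a}=\sup\{x_n(z):z\in K\cap W^u(p),\ \theta_n(z)>a/d_n\}.$$
These numbers have period $m$. A point of $K\cap W^u(p)$ with $a/d_n<\theta_n<(a+1)/d_n$ satisfies
$$c_{n,d_n-a-1}\le x_n\le c_{n,d_n-a},$$
and equality holds for only countably many points.

Since $\theta_{n+1}=\pm d_n\theta_n\pmod2$, any finite sequence of these conditions at consecutive times holds on an interval of heights. So it holds at uncountably many points. Hence the $c_{n,a}$ increase strictly with $a$, and every cell is nonempty. ∎

*Proof of Theorems 1 and 2.* We now drop the normalization of §3. By Propositions 1.3 and 2.1 and Theorem 7.3, three conditions are equivalent: maximal entropy, the existence of a full cut system, and the existence of a critical family.

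Propositions 2.1 and 2.2 give the count, the conjugacy and the tangencies, with $\ell=\#T$. The tangencies are quadratic by (B). If $T=\emptyset$, then $f|K$ is expansive, so it is hyperbolic by (B).

It remains to realize a given $T$. Start with $b_n=0$, and with $p_n$ equal to $\epsilon_n$ times the Chebyshev polynomial of degree $d_n$ on $[-1,1]$. Its value at the $a$th critical point is $e^{n,a}_{n+1}$. By Lagrange interpolation, perturb these values to $(1+\xi_{n,a})e^{n,a}_{n+1}$, keeping $p_n(\pm1)$ fixed.

For each fold, define a sequence at $\xi=0$ as follows. Let $x_n$ be the $a$th critical point. For $j>n$, let $x_j=e_j$. For $j<n$, let $x_j$ be the preimage of $x_{j+1}$ in the outer lap of sign $e_j$. This sequence tends to repelling cycles in both directions, and it satisfies (0.2) with a uniform margin.

The Implicit Function Theorem in the space of bounded sequences now applies. For small $\xi$ and $(b_j)$, and for $c$ near the critical point, it gives a nearby sequence with $x_n=c$ that solves (0.1) at all times except $n$. The remaining error
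$$e_{n+1}\big(p_n(c)-x_{n+1}-b_nx_{n-1}\big)$$
has a nondegenerate maximum $M_{n,a}$ in $c$. At the starting map, $M=0$ and $\partial M/\partial\xi$ is the identity.

So for small nonzero $b_j$ of the prescribed signs, we can make $M_{n,a}=0$ for the folds in $T$, and $M_{n,a}$ small and positive for the others. The zeros of the errors then give critical families.

For a fold outside $T$ there are two zeros, so the interval (2.1) is not a point. For a fold in $T$ there is a double zero. Differentiating in $c$ then gives a nonzero tangent vector with bounded orbit, so the solution is a tangency. By Proposition 2.2, the folds whose codes are identified are exactly those in $T$. ∎
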